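\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\E{\mathbb{E}}
\def\L{\mathcal{L}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\G{\Gamma}
\def\e{\epsilon}
\def\vp{\varphi}
\def\ee{\mathbf{e}}
\def\SL{\mathrm{SL}}

\title[Congruence transfer operators]{Expanding maps and congruence transfer operators:\\ the optimal unconditional bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Magee, Oh and Winter bounded the congruence transfer operators of an expanding Markov map under two hypotheses: non local integrability of the roof function, and a combinatorial mixing property of the cocycle. We obtain a bound that uses neither hypothesis, covers all moduli and all frequencies, and loses no power of the modulus. For $\SL_2$, the gap at a large level $q$ and frequency $b$ is uniform while $|b|$ is polynomial in $q$. Beyond that range it is at least $(\chi/2-o(1))\log q/\log|b|$, where $\chi$ is the Lyapunov exponent, and we show that the constant $\chi/2$ is optimal. We also construct a smooth roof function for which Dolgopyat's estimate holds at level one and fails at every other level free of small primes.
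\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work with the Markov maps studied by Naud \cite{NAUD} and by Magee, Oh and Winter \cite{MOW}. Let $I\subset\R$ be the union of $k\ge2$ disjoint compact intervals $I_1,\dots,I_k$, and let $T:I\to\R$ be a $C^2$ map with the following properties.
\begin{description}
\item[Expansion] For some $D>0$ and $\gamma>1$, we have $|(T^n)'|\ge D^{-1}\gamma^n$ wherever $T^n$ is defined.
\item[Markov and mixing] The set $T(I_i)$ contains $I_j$ as soon as it meets its interior. Put $A_{ij}=1$ in this case and $A_{ij}=0$ otherwise. Then $A^{p_0}>0$ for some $p_0$.
\end{description}
A word $w=w_1\dots w_n$ is admissible if $A_{w_iw_{i+1}}=1$ for all $i$. If also $A_{w_nj}=1$, it defines a branch
\[
x\mapsto wx=(T|_{I_{w_1}})^{-1}\circ\dots\circ(T|_{I_{w_n}})^{-1}(x)
\]
of $T^{-n}$ on $I_j$. Sums involving $wx$ run over the words for which this is defined. The intervals $w(I_j)$ are the \emph{cylinders}, and $K$ is the Cantor set of points coded by infinite admissible sequences.

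Fix a real function $\tau\in C^1(I)$ and matrices $g_1,\dots,g_k\in\SL_d(\Z)$, where $d\ge2$. We write
\[
\tau^n=\sum_{i=0}^{n-1}\tau\circ T^i,\qquad g_w=g_{w_n}\cdots g_{w_1},\qquad \G_q=\SL_d(\Z/q\Z).
\]
Given $s=a+ib$ and a finite dimensional unitary representation $(\pi,V)$ of $\G_q$, the transfer operator
\[
\L_{s,\pi}f(x)=\sum_{i}e^{-s\tau(ix)}\pi(g_i)f(ix)
\]
acts on $C^1(I;V)$, normed by $\|f\|_{C^1}=\|f\|_\infty+\|f'\|_\infty$. For the regular representation $\C^{\G_q}$ we call it $\L_{s,q}$. With $P$ the pressure and $\mu_a$ the equilibrium state of $-a\tau$ on $K$, set
\[
\lambda_a=e^{P(-a\tau)},\qquad \chi_a=\int\log|T'|\,d\mu_a\ \ge\log\gamma .
\]
If $\tau$ is eventually positive, meaning that some $\tau^n$ is positive, then $s_0$ denotes the solution of $\lambda_{s_0}=1$.

For $x\in I_j$ and an admissible past $\xi=\dots\xi_{-1}\xi_0$ with $A_{\xi_0j}=1$, put
\[
D_\xi(x)=\sum_{n\ge0}\frac{d}{dx}\,\tau(\xi_{-n}\dots\xi_0x).
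\]
The \emph{non local integrability} property (NLI) says that $D_\xi(x)\ne D_\eta(x)$ for some $x\in K$ and some pasts $\xi,\eta$. The real functions without this property form a closed subspace $\I$ of $C^1(I)$.

The main theorem of \cite{MOW} concerns the case where $d=2$, the $g_i$ freely generate a semigroup, and $\tau$ is eventually positive. It assumes (NLI), and also a flattening property (MIX) of the semigroup, which is verified there for square free moduli. For $a$ near $s_0$ its conclusions are
\begin{align}
\|\L_{s,q}^mf\|_{C^1}&\le Cq^C\rho_0^m\|f\|_{C^1} &&\text{if }|b|\le b_0,\ f\in C^1(I;\C^{\G_q}\ominus1),\label{old1}\\
\|\L_{s,q}^m\|_{C^1}&\le C_\eta|b|^{1+\eta}\rho_\eta^m &&\text{if }|b|>b_0.\label{old2}
\end{align}
Here $\rho_0,\rho_\eta<1$, the number $\eta>0$ is arbitrary, the allowed range of $a$ depends on $\eta$, and $q$ is coprime to a fixed integer in \eqref{old1}.

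Call an admissible word $w$ a \emph{loop at $i$} if $w_1=i$ and $A_{w_ni}=1$. Our only standing assumption on the cocycle is this:
\begin{center}
\emph{the $g_w$, for $w$ a loop at $1$, generate a Zariski dense subgroup of $\SL_d$.}
\end{center}
It holds in the setting of \cite{MOW}. Indeed, two distinct first return loops then generate a free semigroup, while a subgroup of $\SL_2(\Z)$ that is not Zariski dense is virtually cyclic.

The \emph{level} of an irreducible representation of $\G_q$ is the least $q'\mid q$ such that it factors through $\G_{q'}$. Let $V_q(Q)\subset\C^{\G_q}$ be the sum of the irreducible subrepresentations of level at least $Q$. Thus $E_q=V_q(q)$ is the new subspace, and $V_q(Q)=\C^{\G_q}\ominus1$ when $Q\ge2$ and $q$ has no prime factor below $Q$.

\begin{thm}[Main Theorem]\label{main}
For each $\e\in(0,1)$ there is $q_0=q_0(\e)$ with the following property. For every real $\tau\in C^1(I)$ and compact $J\subset\R$ there is $C>0$ such that
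\[
\|\L_{s,q}^mf\|_\infty+\frac{\|(\L_{s,q}^mf)'\|_\infty}{1+|b|}\le C\lambda_a^m e^{-rm}\|f\|_{C^1},\qquad
r=\frac{(1-\e)(d-1)\chi_a\log Q}{2\log(1+|b|)+C\log Q},
\]
for all $q\ge Q\ge q_0$, $a\in J$, $b\in\R$, $m\ge0$ and $f\in C^1(I;V_q(Q))$.
\end{thm}

From now on $q_0$ without an argument means $q_0(1/2)$. Taking $Q=q_0$ gives \eqref{old1} \emph{without the factor $q^C$}, for any $b_0$, with neither (NLI) nor (MIX). Moduli with small prime factors are allowed, at the cost of discarding finitely many irreducible representations. In any range $|b|\le Q^B$ we also get \eqref{old2} on $V_q(Q)$, with $\eta=0$.

One would most like a gap that is uniform in all $q$ and $b$ for every $\tau$. This is false. In fact the rate in Theorem \ref{main} is attained, including its leading constant.

\begin{thm}\label{sharp}
Fix $a>0$ and sequences $q_j\to\infty$ and $b_j>0$ with $\log b_j/\log q_j\to\infty$. Let $\rho_j$ be the spectral radius of $\L_{a+ib_j,q_j}$ on $C^1(I;E_{q_j})$. Then for all $\tau$ in a residual subset of $\I$,
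\[
\liminf_{j\to\infty}\ \frac{\log b_j}{\log q_j}\,\log\frac{\lambda_a}{\rho_j}=\frac{(d-1)\chi_a}{2}.
\]
\end{thm}

By \cite[Proposition 2.2]{MOW}, the estimate \eqref{old2} holds for all $q$ when $\tau$ is eventually positive and has (NLI). As noted there, the proof only needs the twist to be unitary and locally constant. On the other hand, adding a constant to $\tau$ does not change $\lambda_a/\rho_j$, so in Theorem \ref{sharp} we can arrange $a=s_0$. Hence, among eventually positive functions, \emph{those with (NLI) form exactly the $C^1$ interior of the set where \eqref{old2} holds for all $q$.}

The next hope would be to replace (NLI) by the necessary condition that \eqref{old2} hold for $q=1$. This is false too.

\begin{thm}\label{cover}
Suppose that all $A_{ij}=1$, as is the case for the continued fraction maps of \cite{MOW}. There is a positive $\tau\in C^\infty(I)$ with $s_0=1$ such that:
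\begin{enumerate}
\item the estimate \eqref{old2} holds for $q=1$;
\item for every $q>1$ with no prime factor below $q_0$, there are $b_j\to\infty$ and $m_j$ with $m_j/\log b_j\to\infty$ and $\|\L_{1+ib_j,q}^{m_j}\|_{C^1}\ge e^{-o(m_j)}$.
\end{enumerate}
In particular, at no such level $q$ is there a bound $C|b|^B\rho^m$ with $\rho<1$ for large $|b|$.
\end{thm}

These phenomena do not occur in the analytic category.

\begin{coro}\label{analytic}
Let $\tau$ be eventually positive. Suppose that $T$ and $\tau$ are real analytic, or that $\tau$ has (NLI). For each $\eta>0$ there are $C,\e>0$ and $\rho<1$ such that
\[
\|\L_{s,q}^mf\|_{C^1}\le C(1+|b|)^{1+\eta}\rho^m\|f\|_{C^1}
\]
for all $|a-s_0|<\e$, $b\in\R$, $q\ge q_0$, $m\ge0$ and $f\in C^1(I;V_q(q_0))$.
\end{coro}

There is a consequence for counting in congruence classes. Fix $x\in I$ and $\Psi\in C_c^\infty(\R)$. For $g\in\G_q$ put
\[
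N_q(t,g)=\sum_{w:\ g_w\equiv g\bmod q}\Psi\big(\tau^{|w|}(wx)-t\big),\qquad N(t)=\sum_{g\in\G_q}N_q(t,g).
\]

\begin{coro}[Main Corollary]\label{count}
For every eventually positive $\tau\in C^1(I)$ there are $C,c>0$ such that, if $t\ge1$ and the least prime factor $p$ of $q$ is at least $q_0$, then
\[
\Big(\sum_{g\in\G_q}\Big|N_q(t,g)-\frac{N(t)}{|\G_q|}\Big|^2\Big)^{1/2}\le C\exp\Big(s_0t-c\min\big(t,\sqrt{t\log p}\big)\Big).
\]
Under the hypotheses of Corollary \ref{analytic}, the right side can be replaced by $Ce^{(s_0-c)t}$.
\end{coro}

We now describe the closest earlier work. A gap of the shape $\e\min(1,\log q/\log|b|)$ goes back to Bourgain, Gamburd and Sarnak \cite{BGS}. They treat Schottky groups and square free $q$, with a small unspecified $\e$ and a loss polynomial in $q$ and $|b|$. Oh and Winter \cite{OW} obtained a uniform gap by adapting the method of Dolgopyat \cite{DOLG}. Bourgain, Kontorovich and Magee \cite{BKM} bypassed (MIX) using the expansion theorem of Bourgain and Varj\'u \cite{BV}. This gives \eqref{old1} and \eqref{old2} for Schottky and continued fraction semigroups with the geometric roof function \cite[Theorem 4]{MOW2}. Sarkar \cite{SAR1,SAR2} has extended the theory to $\mathrm{SO}(n,1)$. The estimates in all of these papers lose a power of $q$. Like \cite{BKM}, we use \cite{BV} and do not prove (MIX) itself. We do not use the flattening theorem for general moduli in the recent preprint of Zhang \cite{ZHANG}.

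Thus the new points in Theorem \ref{main}, besides its generality, are the absence of any polynomial loss and the optimal leading constant. That constant does not depend on the expansion constant of the cocycle. The expansion constant enters only through $C$, and we do not determine the optimal gap when $\log|b|=O(\log q)$.

\subsection{Ideas of proof}
This subsection is informal. We replace a vector valued function $f$ by the rank one operator $ff^*$, a classical device from the study of weak mixing. This erases the phases $e^{-ib\tau}$ and leaves a transfer operator with real parameter, twisted by $\pi\otimes\bar\pi$. Expansion drives $ff^*$ towards an operator commuting with a large subgroup, and such an operator has norm at most about $|f|^2/\dim\pi$. The use of high multiplicity is in the spirit of \cite{SX,BGS,BKM}.

We therefore gain a factor $(\dim\pi)^{-1/2}$ as soon as the oscillation of $f$ has been smoothed out. At frequency $b$ the smoothing takes $\chi_a^{-1}\log|b|$ steps. Since $\dim\pi\ge q^{d-1-o(1)}$, this gives the rate in Theorem \ref{main}.

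In the other direction, a $C^1$ small perturbation of $\tau$ can prescribe the phases on words of almost that length. We cut orbits into blocks using a marker word, and choose the phases so that each block loses only $(\dim\pi)^{-1/2}$. It is easier to do this with weights in the unit disc, and subharmonicity of the spectral radius then converts the weights into phases. For Theorem \ref{cover} we give opposite signs to two blocks that differ by exchanging two subwords. They cancel at level one. At level $q$ they do not, since $\G_q$ is not abelian.

\section{Ingredients}

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $q$, $\pi$ or $b$.

\subsection{Normalization}
We use the Ruelle--Perron--Frobenius theorem on $C^1(I)$ and the associated perturbation theory; see \cite{PP,NAUD} and \cite[Section 2]{MOW}. The scalar operator $\L_{a,1}$ has a positive eigenfunction $h=\lim\lambda_a^{-n}\L_{a,1}^n1$ in $C^1(I)$. The quantities $h$, $\lambda_a$ and $\chi_a$ depend continuously on $a\tau\in C^1(I)$. For $|w|=n$ put
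\[
p_w(x)=\lambda_a^{-n}e^{-a\tau^n(wx)}h(wx)/h(x),
\]
and let $\partial w(x)$ be the derivative of the branch $w$. Uniformly for $a\in J$,
\begin{equation}\label{weights}
\sum_{|w|=n}p_w(x)=1,\qquad p_{uv}(x)=p_u(vx)p_v(x),\qquad C^{-n}\le p_w(x)\le Ce^{-cn}.
\end{equation}
By expansion, the functions $\log p_w$, $\log|\partial w|$ and $\tau^n\circ w$ have derivatives bounded independently of $w$. We refer to this as \emph{bounded distortion}.

The normalized operator $L_{s,\pi}f=\lambda_a^{-1}h^{-1}\L_{s,\pi}(hf)$ satisfies
\[
L_{s,\pi}^nf(x)=\sum_{|w|=n}p_w(x)e^{-ib\tau^n(wx)}\pi(g_w)f(wx).
\]
It suffices to prove Theorem \ref{main} for this operator, without the factor $\lambda_a^m$. Put $\beta=1+|b|$. Differentiating, we find $C_1\ge1$ such that
\begin{equation}\label{LY}
\|L_{s,\pi}^nf\|_\infty\le\|f\|_\infty,\qquad
\|(L_{s,\pi}^nf)'\|_\infty\le C_1\beta\|f\|_\infty+D\gamma^{-n}\|f'\|_\infty .
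\end{equation}

The function $P(-a\tau-\nu\log|T'|)$ is analytic in $(a,\nu)$, and its $\nu$-derivative at $\nu=0$ is $-\chi_a$. So for each $\e\in(0,1)$ there is $\nu\in(0,1]$ such that, for all $a\in J$,
\begin{equation}\label{moment}
\sum_{|w|=n}p_w|\partial w|^{\nu}\le Ce^{-\nu(1-\e)\chi_an},\qquad
\sum_{|w|=n}p_w|\partial w|^{-\nu}\le Ce^{\nu(1+\e)\chi_an}.
\end{equation}

\subsection{Expansion}
Let $S_n$ be the set of elements $g_u^{-1}g_{v}$, where $u,v$ are loops at $1$ of length $n$, and let $H_n=\langle S_n\rangle$. Groups of this kind are used in \cite{BKM,SAR1}.

\begin{lemma}
Some $H_{n_0}$ is Zariski dense in $\SL_d$.
\end{lemma}

\begin{proof}
For a loop $z$ at $1$ we have
\[
g_{uz}^{-1}g_{vz}=g_u^{-1}g_v,\qquad g_{zu}^{-1}g_{zv}=g_z^{-1}(g_u^{-1}g_v)g_z .
\]
There are loops of every length at least $p_0$. So the groups $H_{jp_0}$ increase, their union $H_\infty$ contains every $H_n$, and $g_z^{-1}H_\infty g_z\subset H_\infty$. By our standing assumption, the Zariski closure of $H_\infty$ is normal in $\SL_d$. It contains the commutator $g_{uv}^{-1}g_{vu}$ for any two loops $u,v$ at $1$, so it is not central. Hence it is $\SL_d$.

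Finite subgroups of $\SL_d(\Z)$ have bounded order, so $H_{jp_0}$ is infinite for large $j$. The identity components of the Zariski closures of the $H_{jp_0}$ therefore stabilize at a nontrivial connected group. This group is normalized by $H_\infty$, so it is $\SL_d$.
\end{proof}

We need two results about a Zariski dense subgroup of $\SL_d(\Z)$ with a fixed finite symmetric generating set. By strong approximation \cite{MVW,NORI}, its closure in $\SL_d(\widehat\Z)$ is open. By \cite[Theorem 1]{BV}, the Cayley graphs of its reductions modulo all $q$ form an expander family.

Apply these to $H_{n_0}$. There is an integer $q_*$ such that, for every $q$, the image of $H_{n_0}$ in $\G_q$ contains the image $\Lambda_q$ of the principal congruence subgroup of level $q_*$. The subgroup $\Lambda_q$ is normal, of index at most $|\G_{q_*}|$. There is also $\delta_0>0$ such that, in every unitary representation $\pi$ of any $\G_q$ without nonzero $\Lambda_q$-invariant vectors,
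\begin{equation}\label{gap}
\max_{g\in S_{n_0}}|\pi(g)\ee-\ee|\ge\delta_0|\ee|\qquad\text{for all vectors }\ee .
\end{equation}
We always take $q_0(\e)>q_*$.

\subsection{Dimensions of representations}
The following is well known.

\begin{lemma}\label{dim}
The least dimension of an irreducible representation of level $q$ is $q^{d-1+o(1)}$.
\end{lemma}

\begin{proof}
Irreducible representations are tensor products over the prime powers dividing $q$, and $q$ has $o(\log q)$ distinct prime factors. So it suffices to show that for $q=p^n$ the least dimension lies between $q^{d-1}/8$ and $2q^{d-1}$.

Let $e_{ij}$ be the matrix units. The kernel of $\G_{p^n}\to\G_{p^{n-1}}$ is normally generated by $1+p^{n-1}e_{12}$. Hence a representation of level $q$ contains a character of order $q$ of the abelian group $\{1+\sum_{j\ge2}x_je_{1j}\}$. For $d\ge3$, the group $\SL_{d-1}(\Z/q\Z)$ permutes the $q^{d-1}(1-p^{1-d})$ such characters transitively. For $d=2$, the orbit of such a character under diagonal matrices is indexed by the squares of units, of which there are at least $q/8$. This gives the lower bound.

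For the upper bound, $1+p^{n-1}e_{12}$ acts nontrivially on the functions on $\mathbf P^{d-1}(\Z/q\Z)$, and this set has at most $2q^{d-1}$ points.
\end{proof}

\section{Bounds for transfer operators: zero imaginary part}

Results close to the next one, for spectral radii, are proved in \cite[Appendix A]{CDS} and \cite{DOUG}. We need a uniform bound for the norm.

\begin{prop}\label{real}
There are $C>0$ and $\theta<1$ such that $\|L_{a,\pi}^n\|_{C^1}\le C\theta^n$ for all $n$, all $a\in J$, all $q$, and all unitary representations $\pi$ of $\G_q$ without nonzero $\Lambda_q$-invariant vectors.
\end{prop}

\begin{proof}
Use the equivalent norm $\|f\|_*=\max(\|f\|_\infty,\|f'\|_\infty/4C_1)$, and let $\|f\|_*\le1$. Fix a long loop $u$ at $1$ and put $n=|u|+n_0+p_0$. Given $x\in I$, choose a word $z$ of length $p_0$ that begins with $1$ and for which $zx$ is defined.

As $v$ runs over the loops at $1$ of length $n_0$, the points $uvzx$ lie in the interval $u(I_1)$. Let $\ee$ be the value of $f$ at one of them. The vectors
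\[
\ee_v=\pi(g_{uvz})f(uvzx)=\pi(g_z)\pi(g_v)\pi(g_u)\ee+O(\gamma^{-|u|})
\]
lie in the unit ball. Each occurs with weight at least $C^{-n}$ in the convex combination $L_{a,\pi}^nf(x)$.

If $|\ee|\le1/2$, then one of the $\ee_v$ has norm at most $1/2$. Otherwise apply \eqref{gap} to $\pi(g_u)\ee$. If $u$ is long enough, this gives $v_1,v_2$ with $|\ee_{v_1}-\ee_{v_2}|\ge\delta_0/4$. The parallelogram law then yields $|\ee_{v_1}+\ee_{v_2}|\le2-\delta_0^2/64$. In both cases $|L_{a,\pi}^nf(x)|\le1-c$, with $c$ independent of $f,x,a,\pi$.

For long $u$, \eqref{LY} gives $\|(L_{a,\pi}^nf)'\|_\infty\le2C_1$. So $\|L_{a,\pi}^n\|_*\le\max(1-c,1/2)$. Now iterate, using \eqref{LY} for the remaining steps.
\end{proof}

\section{Bounds for transfer operators: arbitrary imaginary part}\label{upper}

Fix $\e\in(0,1)$, and let $\nu$ be as in \eqref{moment}.

\subsection{Removing the phases}

\begin{prop}\label{key}
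Let $(\pi,V)$ be a unitary representation of $\G_q$ in which every nonzero $\Lambda_q$-invariant subspace has dimension at least $\Delta$. If $\|f\|_\infty\le1$, then for all $n,t\ge0$, $a\in J$ and $b\in\R$,
\[
\|L_{s,\pi}^{n+t}f\|_\infty^2\le\frac1\Delta+C\theta^t+C\big(\|f'\|_\infty e^{-(1-\e)\chi_an}\big)^\nu .
\]
\end{prop}

\begin{proof}
Give $\mathrm{End}(V)$ the Hilbert--Schmidt norm, so that conjugation by $\pi$ is a unitary representation $\mathrm{Ad}\,\pi$. Write $\mathcal A=L_{a,\mathrm{Ad}\,\pi}$ and $F(x)=f(x)f(x)^*$. For a unit vector $\ee$, the Cauchy--Schwarz inequality gives
\[
|\langle L_{s,\pi}^mf(x),\ee\rangle|^2\le\sum_{|w|=m}p_w(x)|\langle\pi(g_w)f(wx),\ee\rangle|^2=\langle\mathcal A^mF(x)\ee,\ee\rangle .
\]
So it is enough to bound the operator norm of $\mathcal A^{n+t}F(x)$. Note that $\mathcal A$ does not increase the supremum of the operator norm, and that the operator norm is at most the Hilbert--Schmidt norm.

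Fix points $x_j\in I_j$, and for $x\in I_j$ define
\[
G(x)=\sum_{|w|=n}p_w(x)\,\pi(g_w)F(wx_j)\pi(g_w)^{-1}.
\]
Then $G(x)$ is positive semidefinite with trace at most $1$, and $\|G\|_{C^1}\le C$ by bounded distortion. Also
\[
|F(wx)-F(wx_j)|\le\min\big(2,\,C\|f'\|_\infty|\partial w(x)|\big)\le C\big(\|f'\|_\infty|\partial w(x)|\big)^\nu .
\]
By \eqref{moment}, $\|\mathcal A^nF-G\|_\infty$ is bounded by the last term in the proposition.

Write $G=G_0+G_1$, where $G_0$ is the average of $G$ under conjugation by $\pi(\Lambda_q)$. Since $\Lambda_q$ is normal, $G_1$ takes values in a subrepresentation of $\mathrm{Ad}\,\pi$ without nonzero $\Lambda_q$-invariant vectors. Proposition \ref{real} gives $\|\mathcal A^tG_1\|_\infty\le C\theta^t$.

Finally, $G_0(x)$ is positive semidefinite, has trace at most $1$, and commutes with $\pi(\Lambda_q)$. Each of its eigenvalues therefore has multiplicity at least $\Delta$. So its operator norm is at most $1/\Delta$, and the same holds for $\mathcal A^tG_0(x)$.
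\end{proof}

\subsection{Proof of main Theorem \ref{main}}
Let $V=V_q(Q)$ and $L=L_{s,\pi}$. An irreducible representation of $\G_q$ is spanned by at most $|\G_{q_*}|$ translates of any nonzero $\Lambda_q$-invariant subspace. By Lemma \ref{dim}, for $Q\ge q_0(\e)$ we may therefore apply Proposition \ref{key} with
\[
\Delta=Q^{(1-\e)(d-1)},\qquad\text{and we may assume}\qquad \vartheta:=(3/\Delta)^{1/2}\le\Delta^{-(1-\e)/2}.
\]
Splitting $m$ into two nearly equal parts in that proposition gives
\begin{equation}\label{short}
\|L^mf\|_\infty^2\le\Delta^{-1}+Ce^{-cm}\qquad\text{if }\|f\|_{C^1}\le1 .
\end{equation}

Define $\|f\|_*=\max\big(\|f\|_\infty,\|f'\|_\infty/(C_1\beta\Delta)\big)$ and
\[
t=\lceil C_2\log\Delta\rceil,\qquad n=\Big\lceil\frac{\log\beta}{(1-\e)\chi_a}\Big\rceil+t,\qquad N=n+t,
\]
where $C_2$ is a large constant. If $\|f\|_*\le1$, then each of the three terms in Proposition \ref{key} is at most $1/\Delta$. By \eqref{LY}, the derivative part of $\|L^Nf\|_*$ is at most $\Delta^{-1}+D\gamma^{-N}\le2/\Delta\le\vartheta$. Hence
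\[
\|L^N\|_*\le\vartheta .
\]

Now let $\|f\|_{C^1}\le1$. By \eqref{short} and \eqref{LY}, we already have $\|L^tf\|_*\le\vartheta$. So for $m\ge t$,
\[
\|L^mf\|_\infty\le\vartheta^{1+\lfloor(m-t)/N\rfloor}\le\vartheta^{m/(N+t)} .
\]
For $m<t$, \eqref{short} gives $\|L^mf\|_\infty\le\vartheta^{m/(N+t)}+Ce^{-cm}$. Moreover
\[
\frac{\log(1/\vartheta)}{N+t}\ge r:=\frac{(1-\e)^3(d-1)\chi_a\log Q}{2\log\beta+C_3\log Q}
\]
for a constant $C_3$. Enlarging $C_3$ makes $r$ uniformly as small as we wish. Thus $\|L^mf\|_\infty\le Ce^{-rm}$ for all $m$.

For the derivative, fix $l$ with $D\gamma^{-l}\le1/2$, and arrange that $e^{rl}\le3/2$. By \eqref{LY},
\[
\|(L^{m+l}f)'\|_\infty\le C\beta e^{-rm}+\tfrac12\|(L^mf)'\|_\infty .
\]
Induction gives $\|(L^mf)'\|_\infty\le C\beta e^{-rm}$. The theorem follows on replacing $\e$ by $\e/3$. \qed

\section{Construction of large eigenvalues}

In this section we prove Theorem \ref{sharp}.

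\subsection{Functions without (NLI)}

\begin{lemma}\label{cob}
If $\tau\in\I$, there is $\psi\in C^1(\R)$ such that $\kappa=\tau+\psi-\psi\circ T$ has $\kappa'=0$ on $K$. If $T$ and $\tau$ are real analytic, then $\kappa$ is constant on each interval $i(I_j)$.
\end{lemma}

\begin{proof}
For each $j$ choose a past $\xi^j$ that can precede $j$, and choose $\psi$ with $\psi'=D_{\xi^j}$ on $I_j$. If $A_{ij}=1$ and $x\in K\cap I_j$, then
\[
\psi'(x)=D_{\xi^j}(x)=D_{\xi^ii}(x)=\frac d{dx}\big(\tau(ix)+\psi(ix)\big),
\]
which says that $\kappa'(ix)=0$. In the analytic case each $D_\xi$ is real analytic \cite[pp.~129--130]{NAUD}. Since $K\cap I_j$ is infinite, the identity then holds on all of $I_j$.
\end{proof}

The transfer operators of $\tau$ and $\kappa$ are conjugate under multiplication by $e^{s\psi}$, and the two functions have the same $\lambda_a$ and $\chi_a$. Cutting off $\kappa'$ near $K$ shows that $\kappa$ is a $C^1$ limit of functions that are constant on all cylinders of some length. Such functions lie in $\I$, and so do coboundaries. The main step is the following.

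\begin{prop}\label{large}
Let $\kappa\in C^1(I)$ be real and constant on all cylinders of some length. Let $a>0$ and $0<\e<1/10$, and let $\lambda,\chi$ be the numbers $\lambda_a,\chi_a$ for $\kappa$. Suppose that $q\to\infty$ and $\log b/\log q\to\infty$. Then there are functions $\vp\ge0$ in $\I$, with $\|\vp\|_{C^1}\to0$, such that the operator $\L_{s,q}$ for $\kappa+\vp$ has spectral radius at least
\[
\lambda\exp\Big(-\frac{1+o(1)}{1-3\e}\cdot\frac{(d-1)\chi\log q}{2\log b}\Big)
\]
on $C^1(I;E_q)$.
\end{prop}

\begin{proof}[Proposition \ref{large} implies Theorem \ref{sharp}]
Theorem \ref{main} bounds the lower limit from below, for every $\tau$. For the other inequality, let $O_{j,\eta}$ be the set of $\tau\in\I$ for which
\[
\frac{\rho_j}{\lambda_a}>\max\Big(\gamma^{-1},\ \exp\Big(-(1+\eta)\frac{(d-1)\chi_a\log q_j}{2\log b_j}\Big)\Big).
\]
By \eqref{LY} and Hennion's theorem \cite{HEN}, the essential spectral radius is at most $\lambda_a/\gamma$. So on $O_{j,\eta}$ the spectral radius is attained at an isolated eigenvalue of finite multiplicity, and $O_{j,\eta}$ is open.

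We have $\lambda_a(\kappa+\vp)\le\lambda$ and $\chi_a(\kappa+\vp)\to\chi$. By the proposition and the remarks before it, $\bigcup_{j\ge j_0}O_{j,\eta}$ is dense in $\I$ for all $j_0$ and all $\eta>0$. Intersect these sets over $j_0$ and over rational $\eta>0$.
\end{proof}

The rest of the section proves Proposition \ref{large}. The weights $p_w$ are those of $\kappa$, and constants may depend on $\kappa$, $a$ and $\e$. Put
\[
n=\lfloor(1-3\e)\chi^{-1}\log b\rfloor .
\]
By Lemma \ref{dim}, we can fix an irreducible representation $(\pi,V)$ of level $q$ and dimension $q^{d-1+o(1)}$.

\subsection{Markers and blocks}
Let $p(w)=\sup_xp_w(x)$. By \eqref{weights} and bounded distortion, $p_w(x)\asymp p(w)$ whenever $wx$ is defined, and $p(uv)\asymp p(u)p(v)$ for admissible $uv$.

Take distinct first return loops $u,v$ at $1$. The word $u^lv$ is not a proper power. So its lexicographically least rotation $M$ is a Lyndon word, and two occurrences of $M$ can never overlap \cite[Chapter 5]{LOT}. It is a loop at some letter $i$, and $p(M)\asymp p(u^lv)$. Given a small constant $c_1$, we can therefore choose $l$ so that
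\[
c\,c_1/n\le p(M)\le c_1/n .
\]
Then $|M|\asymp\log n$. Fix a point $x\in K$ that begins with $M$.

A \emph{block} is a word $B=My$, where $y$ is a loop at $i$ such that
\begin{enumerate}
\item $n\le|y|\le(1+\e)n$, and $g_{My}\bmod q$ lies in $\Lambda_q$;
\item $y$ does not contain $M$, and $|\partial y(x)|\ge e^{-(1+\e)\chi|y|}$.
\end{enumerate}
The word $M$ occurs in $BM$ only at the two ends. Since $(1+\e)^2(1-3\e)<1-\e$, the cylinder coded by $BM$ has length greater than $b^{\e-1}$ for large $b$. The weight
\[
W(B)=\lambda^{-|B|}e^{-a\kappa^{|B|}(Bx)}\asymp p(M)p_y(x)
\]
does not depend on the choice of $x$ once $M$ is long enough. For $g\in\Lambda_q$, let $W(g)$ be the total weight of the blocks with $g_B\equiv g$.

\begin{lemma}\label{blocks}
There are a constant $\sigma\in(0,1]$ and a set $\mathcal G=\mathcal G^{-1}\subset\Lambda_q$ with $|\mathcal G|\ge|\Lambda_q|/2$, such that $W(g)\ge\sigma/|\Lambda_q|$ for all $g\in\mathcal G$.
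\end{lemma}

\begin{proof}
Give a loop $y$ at $i$ the mass $p_y(x)$. By mixing, the loops of any given length at least $p_0$ have total mass at least $c$. The reductions modulo $q_*$ of the $g_y$ form a finite group. So any loop $y$ can be replaced by a loop $zy$, with $|z|$ bounded, for which $g_{Mzy}\equiv1\bmod q_*$. Hence the loops satisfying (1) have total mass $m_0\ge cn$, with $c$ independent of $c_1$.

Apply Proposition \ref{real} in the left regular representation to the component of $\mathbf 1_{I_i}\delta_1$ orthogonal to the $\Lambda_q$-invariant vectors. For loops $y$ of length $t$, it shows that the measure $\sum p_y(x)\delta_{g_y}$ is within $C\theta^t|\G_q|^{1/2}$ in $\ell^1$ of a function constant on cosets of $\Lambda_q$. For $t\ge n$ this error is $o(1)$. So the loops satisfying (1) push forward under $y\mapsto g_{My}$ to a measure within $o(m_0)$ of the uniform measure of mass $m_0$ on $\Lambda_q$.

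Among the loops of length $t$, those containing $M$ have mass at most $tp(M)\le2c_1$. Those violating the derivative condition have mass $o(1)$, by Markov's inequality and \eqref{moment} with $\e/2$. For small $c_1$, condition (2) therefore removes mass at most $m_0/50$. At least three quarters of the elements of $\Lambda_q$ then retain mass $m_0/(2|\Lambda_q|)$. Let $\mathcal G$ be the intersection of this set with its inverse, and note that $p(M)m_0\ge c$.
\end{proof}

\begin{lemma}\label{herm}
There is a function $\alpha$ supported on $\mathcal G$, with $|\alpha|\le1$, such that $R=|\Lambda_q|^{-1}\sum_g\alpha(g)\pi(g)$ has a real eigenvalue $e_0$ with $c(\dim V)^{-1/2}\le e_0\le1$.
\end{lemma}

\begin{proof}
Let $U$ be a unitary operator on $V$ with eigenvalues $\zeta_l$. For a standard complex Gaussian vector $\ee$, we have $\langle U\ee,\ee\rangle=\sum\zeta_lY_l$ with independent exponential variables $Y_l$. Take independent copies $\tilde Y_l$. Comparing second and fourth moments gives
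\[
2\,\E\Big|\sum\zeta_lY_l\Big|\ge\E\Big|\sum\zeta_l(Y_l-\tilde Y_l)\Big|\ge c\sqrt{\dim V}.
\]
So the mean of $|\langle U\ee,\ee\rangle|$ over the unit sphere is at least $c(\dim V)^{-1/2}$. Hence some unit vector $\ee$ satisfies
\[
|\Lambda_q|^{-1}\sum_{g\in\mathcal G}|\langle\pi(g)\ee,\ee\rangle|\ge c(\dim V)^{-1/2}.
\]
For $g\in\mathcal G$, let $\alpha(g)$ be the conjugate of the phase of $\langle\pi(g)\ee,\ee\rangle$, or $0$ if this coefficient vanishes. Then $\alpha(g^{-1})=\overline{\alpha(g)}$, so $R$ is Hermitian. The left side of the last display is $\langle R\ee,\ee\rangle$, and $\|R\|\le1$.
\end{proof}

\subsection{Weights in the unit disc}
Call the maximal cylinders of length at most $b^{\e-1}$ \emph{cells}. They partition $K$. By bounded distortion their mutual distances are at least $cb^{\e-1}$, so there are $O(b^{1-\e})$ of them. For a function $z:K\to\C$ that is constant on cells, define
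\[
\M(z)f(y)=\lambda^{-1}\sum_{j}z(jy)e^{-s\kappa(jy)}\pi(g_j)f(jy),\qquad y\in K.
\]
We let this act on the finite dimensional space of $V$-valued functions of the first $l$ letters, where $l$ is large enough to determine the cell. Let $\Theta(z)$ be the logarithm of its spectral radius. It is subharmonic in each coordinate of $z$ by Vesentini's theorem \cite{VES}, and $\Theta(z)\le0$ when $|z|\le1$.

Put $t_0=(\sigma e_0)^{-1/n}\ge1$, and for a block $B$ put
\[
\omega(B)=t_0^{\,n-|B|}\,\frac{\sigma\,\alpha(g_B)}{|\Lambda_q|\,W(g_B)} .
\]
Lemma \ref{blocks} gives $|\omega(B)|\le1$. Define
\[
z_0(y)=e^{ib\kappa(y)}\cdot
\begin{cases}
1&\text{if $y$ does not begin with $M$},\\
\omega(B)&\text{if $y$ begins with $BM$ for a block $B$},\\
0&\text{otherwise.}
\end{cases}
\]
For large $b$ this function is constant on cells.

Let $f$ equal a vector $\ee$ at the points beginning with $M$, and $0$ elsewhere. A word contributes to $\M(z_0)^mf(x)$ only if it is a concatenation of blocks, and such a decomposition is unique. Therefore, as formal power series,
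\[
\sum_{m\ge0}t^m\M(z_0)^mf(x)=(1-R(t))^{-1}\ee,\qquad R(t)=\sum_Bt^{|B|}W(B)\omega(B)\pi(g_B).
\]
Now $R(t_0)=R/e_0$ has the eigenvalue $1$. So the series cannot converge absolutely at $t_0$ for every $\ee$. We conclude that
\begin{equation}\label{disc}
\Theta(z_0)\ge-\log t_0\ge-\frac{(d-1+o(1))\log q}{2n}.
\end{equation}

\subsection{From weights to phases}
Consider the spiral arc $\Sigma=\{e^{-st}:0\le t\le2\pi/b\}$. It joins $1$ to $1-\delta$, where $0<\delta\le2\pi a/b$. Together with the segment $[1-\delta,1]$, it bounds a domain $\Omega$ in the unit disc. For large $b$ this domain contains the disc $|\zeta|\le e^{-1/n}$.

The harmonic function $H(\zeta)=\Re\big(2\delta/(1+\delta-\zeta)\big)$ is nonnegative on the closed unit disc. It is at least $1$ on the segment, and at most $4\delta n$ for $|\zeta|\le e^{-1/n}$. Suppose that $F$ is subharmonic on $\C$, that $F\le0$ on the closed unit disc, and that $F\le-m\le0$ on $\Sigma$. Then $F\le-m(1-H)$ on $\partial\Omega$, and hence in $\Omega$. This shows that
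\[
\max_\Sigma F\ge\frac{F(\zeta)}{1-4\delta n}\qquad\text{for }|\zeta|\le e^{-1/n}.
\]

Start from $e^{-1/n}z_0$, where $\Theta$ takes the value $\Theta(z_0)-1/n$. Use the last inequality to move the coordinates onto $\Sigma$ one at a time. There are $O(b^{1-\e})$ coordinates, and $b^{1-\e}\delta n\to0$. So we reach a function $z=e^{-s\vp}$, where $0\le\vp\le2\pi/b$ is constant on cells, with
\[
\Theta(z)\ge(1+o(1))\big(\Theta(z_0)-1/n\big).
\]
Interpolating across the gaps between cells extends $\vp$ to a nonnegative element of $\I$ with $\|\vp\|_{C^1}=O(b^{-\e})$. On $K$, the operator $\L_{s,\pi}$ for $\kappa+\vp$ agrees with $\lambda\M(z)$. An eigenvector of $\M(z)$ extends to an element of $C^1(I;V)$, so $\L_{s,\pi}$ has spectral radius at least $\lambda e^{\Theta(z)}$. Since $V$ embeds in $E_q$, Proposition \ref{large} follows from \eqref{disc}. \qed

\section{A Dolgopyat estimate that does not lift}

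In this section we prove Theorem \ref{cover}. All words are now admissible.

\subsection{Construction of the roof function}
Let $\mathcal Q$ be the set of $q>1$ with no prime factor below $q_0$. For $q\in\mathcal Q$, the set $\{g_w\bmod q:|w|=l\}$ is all of $\G_q$ once $l$ is large. Indeed, its size is nondecreasing in $l$. Once the size has stabilized, the set is invariant under left multiplication by $S_{n_0}$, and $H_{n_0}$ maps onto $\G_q$.

Let $n_1$ be a large fourth power, and set
\[
n_{j+1}=n_j^4,\quad \ell_j=7n_j,\quad \e_j=\exp(-n_j^{9/8}),\quad b_j=\frac{2\pi\lceil1/\e_j\rceil}{\e_j},\quad B_j=\frac4{\e_j}.
\]
Choose $q_j\in\mathcal Q$, with every value taken infinitely often, so that the words of length $\sqrt{n_j}-1$ represent all of $\G_{q_j}$.

We will construct functions $\vp_j$ of the first $\ell_j$ letters, with values in $[0,\e_j]$. The corresponding cylinders are at mutual distance at least $e^{-C\ell_j}$. So $\vp_j$ extends to a smooth function $I\to[0,\e_j]$ whose $C^l$ norm is $O_l(\e_je^{Cl\ell_j})$. Put
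\[
X_j=\vp_1+\dots+\vp_j,\qquad \tau=X_\infty+P(-X_\infty).
\]
Then $\tau$ is smooth and positive, and $s_0=1$. All the $X_j$ are as small as we like in $C^1$ if $n_1$ is large.

Suppose that $X=X_{j-1}$ has been chosen. We drop the index $j$ from $n,\ell,\e,q$. On $K$, the function $X$ depends on at most $\sqrt n$ letters. Choose noncommuting $t_1,t_2\in\G_q$ and put $t_0=(t_2t_1)^{-1}$. These three elements are distinct.

The marker is now the word $1^{\sqrt n}2$. A \emph{brick} is a word $w$ of length $n$ that begins with the marker and contains it nowhere else. Its \emph{type} is $g_w\bmod q$. If $U_0,U_1,U_2$ are bricks of types $t_0,t_1,t_2$, we call $U_0U_1U_2$ a \emph{positive block} and $U_0U_2U_1$ a \emph{negative block}. Their cocycles modulo $q$ are $1$ and $t_1t_2t_1^{-1}t_2^{-1}\ne1$ respectively. Exchanging the last two bricks of a block will be called a \emph{swap}.

A \emph{window} is a word of length $\ell$, and $y[i]$ is the window of a word $y$ that starts at position $i$. A window is \emph{good} if it occurs in a concatenation of blocks. It is \emph{initial} if in addition it begins with a block, and its sign is then the sign of that block. We will use two facts.
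\begin{enumerate}
\item[(F1)] A word all of whose windows are good occurs in a concatenation of blocks, with uniquely determined block boundaries. Indeed, in such a concatenation the markers locate the bricks, and the bricks of type $t_0$ locate the blocks. Consecutive good windows share a complete block, so their boundaries agree.
\item[(F2)] A swap in a block that is followed by the marker does not change the Birkhoff sum of $X$ over a stretch containing that block. Indeed, the contribution of a brick depends only on the brick and the marker after it.
\end{enumerate}

To each window $v$ we attach a nonnegative trigonometric polynomial $F_v(t)=\sum_lc_l(v)e^{ilt}$ with $c_0(v)=1$:
\[
F_v(t)=\begin{cases}
1&\text{if $v$ is not good},\\
1\pm\cos t&\text{if $v$ is initial with sign $\pm$},\\
\sum_{|l|<\ell}(1-|l|/\ell)e^{ilt}&\text{otherwise.}
\end{cases}
\]
Choose the values $\vp_j(v)$ independently at random, with density $\e^{-1}F_v\big(b_j(t+X(v))\big)$ on $[0,\e]$. This is a probability density because $\e b_j\in2\pi\Z$.

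Let $0\le a\le2$ and $Z_s(v)=e^{-sX_j(v)}$. Put $s_l=s-ilb_j$ and $\Phi(z)=(1-e^{-z})/z$. Direct integration gives
\[
\E Z_s(v)=\sum_lc_l(v)\Phi(\e s_l)e^{-s_lX(v)}.
\]
We have $|\Phi(z)|\le\min(1,2/|z|)$ for $\Re z\ge0$. So if $l$ is an integer nearest to $b/b_j$, then
\begin{equation}\label{mean}
\E Z_s(v)=c_l(v)\Phi(\e s_l)e^{-s_lX(v)}+O(\ell\e).
\end{equation}

\begin{lemma}\label{conc}
Let $Z(v)$ be independent random variables in the closed unit disc, indexed by windows. On a separate probability space, let $v_1,\dots,v_t$ be random windows, each taking any given value with probability at most $(2/3)^\ell$, and let $|Y|\le1$. Let $S$ be the average over this second space of $Y\prod_iZ(v_i)$, where some factors may be conjugated. Then
\[
\mathbb P\big(|S-\E S|>(2/3)^{\ell/4}\big)\le4\exp\big(-(3/2)^{\ell/2}/4t^2\big).
\]
\end{lemma}

\begin{proof}
Changing one variable $Z(v)$ changes $S$ by at most twice the probability that $v$ is among the $v_i$. The squares of these bounds sum to at most $4t^2(2/3)^\ell$. Apply the bounded differences inequality \cite{MCD} to $\Re S$ and $\Im S$.
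\end{proof}

Lemmas \ref{hs} and \ref{lower} below each describe an event of probability at least $3/4$. We fix $\vp_j$ so that both occur.

\subsection{Bounds at level one}
Let $P_{j,s}f(x)=k^{-1}\sum_ie^{-sX_j(ix)}f(ix)$. We view this as a matrix acting on functions of the first $\ell_j$ letters, with the Euclidean norm. Its norm is at most $1$, since it is dominated entrywise by a doubly stochastic matrix. For a function $Z$ on windows, define
\[
\sigma(Z)=\max_{u_2,u_4}\Big|k^{-\ell}\sum_{u_3}\ \prod_{i=1}^{2\ell}Z\big((u_2u_3u_4)[i]\big)\Big|,
\]
where $u_2,u_3,u_4$ are words of length $\ell$.

\begin{lemma}\label{hs}
With probability at least $3/4$, we have $\|P_{j,s}^{4\ell}\|\le\sigma(\E Z_s)+e^{-\ell/20}$ for all $0\le a\le2$ and $|b|\le B_{j+1}$.
\end{lemma}

\begin{proof}
The squared Hilbert--Schmidt norm $S$ of $P_{j,s}^{4\ell}$ is the average of
\[
\prod_{i=1}^{4\ell}Z_s(y[i])\overline{Z_s(\tilde y[i])},\qquad y=u_1u_2u_3u_4u_5,\quad \tilde y=u_1\tilde u_2\tilde u_3\tilde u_4u_5,
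\]
over eight independent uniform words of length $\ell$. Two of these windows with different starting positions coincide with probability $k^{-\ell}$, as one sees by revealing letters from left to right. The same holds for $y[i]$ and $\tilde y[i]$ when $\ell<i\le3\ell$.

If none of these coincidences occurs, the expectation over $\vp_j$ factorizes over $i$. For $\ell<i\le3\ell$ the factor is $\E Z_s(y[i])\,\overline{\E Z_s(\tilde y[i])}$. The other factors have modulus at most $1$ and do not involve $u_3$ or $\tilde u_3$. Averaging over these two words first gives
\[
\E S\le\sigma(\E Z_s)^2+O(\ell^2k^{-\ell}).
\]
Apply Lemma \ref{conc} on a $k^{-\ell}$-net of values of $s$, which has $\exp(O(n^{9/2}))$ points. Both $S$ and $\sigma(\E Z_s)^2$ are $O(\ell)$-Lipschitz in $s$. So with the required probability, $S\le\sigma(\E Z_s)^2+2(2/3)^{\ell/4}$ for all $s$ in the range. Finally, $\frac18\log\frac32>\frac1{20}$.
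\end{proof}

\begin{lemma}\label{stage}
Let $0\le a\le2$. Then $\|P_{j,s}^{4\ell}\|\le e^{-\ell/25}$ for $B_j\le|b|\le B_{j+1}$. If $j\ge2$, then $\|P_{j,s}^{4\ell}\|\le e^{-\ell/125}$ for $B_{j-1}\le|b|\le B_{j+1}$.
\end{lemma}

\begin{proof}
Let $Z$ be the main term in \eqref{mean}, so that $\sigma(\E Z_s)=\sigma(Z)+O(\ell^2\e)$. Suppose first that $B_j\le|b|\le B_{j+1}$.

If $l=0$, then $|Z|\le1/2$, so $\sigma(Z)\le4^{-\ell}$.

If $|l|\ge2$, then $c_l$ vanishes on initial windows and on windows that are not good. By (F1), every product in the definition of $\sigma(Z)$ is zero.

If $|l|=1$, a product can be nonzero only when all its windows are good. On the set of such $u_3$, swap the first block contained in $u_3$. This is an involution. It changes the sign of exactly one factor $c_l$, and by (F2) it preserves the rest of the product. Again $\sigma(Z)=0$. The first assertion now follows from Lemma \ref{hs}.

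Next let $B_{j-1}\le|b|\le B_j$, so that $l=0$ and $\sigma(Z)\le\sigma(e^{-sX})$. Write $\ell'=\ell_{j-1}$. In the definition of $\sigma(e^{-sX})$, the first $\ell-\ell'$ factors depend only on $u_2$. The average of the product of the others is $k^{\ell'}$ times an entry of $P_{j-1,s}^{\ell+\ell'}$. By the first assertion at stage $j-1$,
\[
\sigma(Z)\le k^{\ell'}\exp\Big(-\frac{\ell'}{25}\Big\lfloor\frac{\ell}{4\ell'}\Big\rfloor\Big)\le e^{-\ell/110}.
\]
Lemma \ref{hs} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}(1)]
Let $P_s$ be the operator on $C^1(I)$ defined like $P_{j,s}$, with $X_\infty$ in place of $X_j$. It satisfies \eqref{LY} for $0\le a\le2$. For large $|b|$, choose $j$ with $\e_j^{-1/2}\le|b|<\e_{j+1}^{-1/2}$. Then Lemma \ref{stage} applies, and $\ell=\ell_j=o(\log|b|)$. Put $t=\lceil3\log|b|/\log\gamma\rceil$, and let
\[
\|f\|_*:=\max(\|f\|_\infty,b^{-2}\|f'\|_\infty)\le1 .
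\]

On $K$, the function $f$ is within $O(1/|b|)$ of a function $f_0$ of the first $t$ letters with $|f_0|\le1$. The function $P_{j,s}^tf_0$ depends only on the first $\ell$ letters. Replacing $X_\infty$ by $X_j$ costs $O(|b|\e_{j+1})=O(1/|b|)$ per step. Hence
\[
\sup_K|P_s^{2t}f|\le k^{\ell/2}\exp\Big(-\frac{\ell}{125}\Big\lfloor\frac t{4\ell}\Big\rfloor\Big)+O(t/|b|)\le|b|^{-c},
\]
where $c\in(0,1)$ depends only on $\gamma$.

The derivatives of $P_s^{2t}f$ and $P_s^{3t}f$ are $O(|b|)$, and each point $wx$ with $|w|=t$ is within $O(\gamma^{-t})$ of $K$. It follows that $\|P_s^{3t}\|_*\le|b|^{-c/2}$. Iterating gives $\|P_s^m\|_{C^1}\le C|b|^3e^{-c'm}$, where $c'>0$ depends only on $\gamma$.

Now $\L_{s,1}=ke^{-sP(-X_\infty)}P_s$ and $|P(-X_\infty)-\log k|\le2\e_1$. For $n_1$ large and $a$ near $1$, we get $\|\L_{s,1}^m\|_{C^1}\le C|b|^3e^{-c'm/2}$. A weighted geometric mean of this and the bound $C|b|\lambda_a^m$ from \eqref{LY} gives \eqref{old2}.
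\end{proof}

\subsection{Lower bounds at level $q$}
Let $s=1+ib_j$, $R=n^{1/4}$ and $m=3nR$, and let $\pi$ be the regular representation of $\G_q$. Choose a unit eigenvector $\ee$ of $\pi(t_1t_2t_1^{-1}t_2^{-1})$ with eigenvalue $\zeta\ne1$. Then $|1-\zeta|\ge|\G_q|^{-1}\ge k^{-\sqrt n}$.

Let $\lambda$, $h$ and $p_w$ be associated with the potential $-X$. Since $X$ is small, we have $1/2k\le p_i\le2/3$ and $h\asymp1$. On $K$, the function $h$ depends on at most $\sqrt n$ letters. Fix $x_0\in K$, and draw a word $y$ of length $m+\ell$ with probability $p_y(x_0)$. Put $Z=e^XZ_s$, so that $|Z|\le1$, and define
\[
S=\sum_yp_y(x_0)\,\mathbf 1\{y[1]\text{ is initial}\}\,\langle\pi(g_{y_1\dots y_m})\ee,\ee\rangle\prod_{i=1}^mZ(y[i]).
\]

\begin{lemma}\label{lower}
With probability at least $3/4$, we have $|S|\ge\exp(-Cn^{3/4})$.
\end{lemma}

\begin{proof}
Reveal the letters of $y$ from right to left. Each window takes a given value with probability at most $(2/3)^\ell$, and two windows coincide with probability at most $(2/3)^\ell$. By \eqref{mean}, $\E Z(v)=c_1(v)+O(\ell\e)$. So by Lemma \ref{conc}, with the required probability, $S$ is within $e^{-cn}$ of the sum $S_0$ obtained by replacing $Z$ with $c_1$.

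By (F1), every word contributing to $S_0$ begins with $R$ blocks. By (F2), swaps in these blocks preserve $p_y(x_0)$. Summing over the $2^R$ choices of signs gives
\[
S_0=(1-1/\ell)^{m-R}\Big(\frac{1-\zeta}2\Big)^R\,\Pi,
\]
where $\Pi$ is at least the probability that $y$ consists of $3R+7$ bricks of types $t_0,t_1,t_2,t_0,\dots$.

A brick of any prescribed type can be formed as $1^{\sqrt n}2\,u\,2\,z$. Here $z$ is any word of the right length without $\sqrt n$ consecutive $1$'s, and $u$ is a word of length $\sqrt n-1$ chosen in terms of $z$. Given the letters to its right, such a brick therefore has probability at least $\frac12(2k)^{-2\sqrt n-1}$. Thus $|S_0|\ge e^{-CR\sqrt n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}(2)]
Let $f$ equal $\ee$ on the cylinders of initial windows and $0$ on those of the other windows. Extend it to $I$ with $\|f\|_{C^1}\le e^{Cn}$. On $K$ we have
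\[
e^{-s\tau}=\omega\,\lambda^{-1}e^{-X}Z\,(1+O(\e))
\]
for a constant $\omega$ of modulus $1$. Also, $h$ takes a single value $h_*$ at the points of $K$ that begin with the marker. So for $x\in K$,
\[
\L_{s,q}^mf(x)=\omega^m\frac{h(x)}{h_*}\Big(\sum_{|w|=m}p_w(x)\prod_{i=1}^mZ((wx)[i])\,\pi(g_w)f(wx)+O(m\e)\Big).
\]
The number $S$ is an average, over points $x\in K$, of the inner product of the last sum with $\ee$. By Lemma \ref{lower}, $\|\L_{s,q}^m\|_{C^1}\ge e^{-Cn}$. Now $m=3n^{5/4}$ and $\log b_j=O(n^{9/8})$, and each $q\in\mathcal Q$ equals $q_j$ infinitely often. This proves the claim.
\end{proof}

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{analytic}}
If $\tau$ has (NLI), use \cite[Proposition 2.2]{MOW} for $|b|>b_0$ and Theorem \ref{main} for $|b|\le b_0$.

Otherwise $T$ and $\tau$ are analytic and $\tau\in\I$. Let $\kappa$ be as in Lemma \ref{cob}. Each $\kappa^n\circ w$ is constant on each $I_j$, so for $\kappa$ the inequality \eqref{LY} holds with $\beta=1$ for all $b$. The argument of Section \ref{upper} involves $b$ only through $\beta$. With $Q=q_0$, it bounds the $m$th power of the operator for $\kappa$ on $C^1(I;V_q(q_0))$ by $C\lambda_a^me^{-cm}$.

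Conjugating back by $e^{s\psi}$ gives the bound $C(1+|b|)^2\lambda_a^me^{-cm}$ for $\tau$. Take a weighted geometric mean with the bound $C(1+|b|)\lambda_a^m$ from \eqref{LY}, and restrict $a$ to a small neighborhood of $s_0$. \qed

\subsection{Proof of main Corollary \ref{count}}
Let $f$ be the constant function with value $\delta_1-|\G_q|^{-1}\in V_q(p)$. Write $\Psi(u)=\int e^{-(s_0+ib)u}F(b)\,db$ with $F$ a Schwartz function. The quantity to be estimated is the norm of
\[
\sum_w\Psi(\tau^{|w|}(wx)-t)\,\pi(g_w)f=e^{s_0t}\sum_n\int e^{ibt}F(b)\,\L_{s_0+ib,q}^nf(x)\,db .
\]
Since $\tau$ is bounded and eventually positive, only the terms with $ct-C\le n\le Ct$ are nonzero.

Put $B=\exp\sqrt{t\log p}$. For $|b|\le B$, Theorem \ref{main} with $Q=p$ gives
\[
|\L_{s_0+ib,q}^nf(x)|\le C\exp\Big(-c\min\big(t,\sqrt{t\log p}\big)\Big).
\]
The range $|b|>B$ contributes $O(1/B)$ to each integral, by \eqref{LY}. The factor $O(t)$ from the sum over $n$ is absorbed by decreasing $c$. For the last assertion, apply Corollary \ref{analytic} with $\eta=1$ for all $b$. \qed

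\end{document}
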